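\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\usepackage{times}
\hypersetup{hidelinks}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\eps{\varepsilon}
\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\val{\mathsf{val}}
\newcommand\Agr{\mathsf{Agr}}
\newcommand\ip[2]{\langle #1,#2\rangle}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}

\title{Multi-Player PCPs and Hypergraph Vertex Cover\\ with Subconstant Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an elementary and quantitatively efficient reduction from label cover to vertex cover in $k$-uniform hypergraphs, for every $k\geq 2$. It shows that the following tasks are quasi-NP-hard on hypergraphs with $N$ vertices:
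\begin{enumerate}
\item For fixed $k$, approximating the minimum vertex cover within factor $k-(\log N)^{-1/6+o(1)}$. The recent proof of the Unique Games Conjecture gives $k-\eps$ for constant $\eps>0$, and Halperin's algorithm shows that our bound is optimal up to the value of the exponent.
\item For fixed $k$ and $\eps>0$, finding an independent set of size $N/2^{(\log N)^{1/2-o(1)}}$ when there is one of size $(1-\frac1k-\eps)N$. The case $k=2$ concerns graphs that are almost bipartite.
\item Approximating the minimum vertex cover within factor $k-\eps$ when $k$ is as large as $(\log N)^{1/7-o(1)}$. For polylogarithmic $k$, [Dinur, Guruswami, Khot, Regev, SICOMP 2005] obtained the factor $\lfloor k/2\rfloor-\eps$.
\end{enumerate}
The only hardness results we use are the PCP theorem and parallel repetition.
\end{abstract}

\section{Introduction}
A vertex cover of a hypergraph is a set of vertices meeting every hyperedge. In $k$-uniform hypergraphs, the smallest one is easily approximated within factor $k$. A recent paper communicated by Karthik C.S.\ and Minzer~\cite{KM} used multilayered PCPs to show that factor $k-\eps$ is NP-hard for $k\geq4$. In that theorem, and in the results that have since settled $k=2$ and $k=3$, both $k$ and $\eps$ are constants. We present a different PCP, and a reduction from it in which $\eps$ may be polylogarithmically small and $k$ polylogarithmically large.

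\subsection{Label Cover}
Our PCP is assembled from independent constraints of one label cover instance.

\begin{definition}
A label cover instance $\Psi$ consists of a simple bipartite graph $(U\cup V,E)$, an alphabet $\Sigma$, and a nonempty constraint $\Phi_e\subseteq\Sigma\times\Sigma$ for each $e\in E$. Its value $\val(\Psi)$ is the largest fraction of constraints satisfied by a labeling $U\cup V\to\Sigma$.
\end{definition}

\begin{definition}
For $T\geq2$, the $T$-player game of $\Psi$ is played by the elements of $[T]=\{1,\ldots,T\}$.
\begin{enumerate}
\item \textbf{Questions:} A seed $s$ consists of an edge $e_{ij}=e_{ji}\in E$ for every pair of distinct players. The smaller of $i,j$ receives the endpoint of $e_{ij}$ in $U$, and the larger receives the endpoint in $V$. The question of a player is the list of the $T-1$ vertices that it receives. For $S\subseteq[T]$, we write $s\sim_S s'$ if every player outside $S$ has the same question in $s$ and in $s'$.
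\item \textbf{Answers:} A partial answer $x$ gives each player $i$ either $x_i=\bot$ or a list $x_i=(x_{ij})_{j\neq i}\in\Sigma^{T-1}$. We let $X(s,S)$ be the set of partial answers that equal $\bot$ exactly on $S$, and in which $x_{ij}$ and $x_{ji}$ satisfy the constraint on $e_{ij}$ for all distinct $i,j\notin S$.
\item \textbf{Closeness:} Put $\Agr(x,y)=\{i : x_i=y_i\neq\bot\}$. The partial answers $x,y$ are close if $|\Agr(x,y)|>T/2$, and far otherwise.
\end{enumerate}
\end{definition}
The set $X(s,S)$ is nonempty and depends only on the $\sim_S$-class of $s$. From now on $S$ ranges over $[T]^m$ for an integer $m\geq1$, and we identify a tuple with the set of its entries.

\begin{definition}
A strategy with $m$ erasures assigns to each seed $s$ and each $S\in[T]^m$ a distribution $\mu_{s,S}$ on $X(s,S)$, so that $\mu_{s,S}=\mu_{s',S}$ whenever $s\sim_S s'$. Its agreement $\zeta(s)$ at $s$ is the probability that two independent samples from the mixture $\E_S\mu_{s,S}$ are close.
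\end{definition}

\subsection{Main Results}
A strategy sees almost the whole seed, so it has no trouble satisfying the constraints. Our first theorem says that it cannot do so while giving nearly the same answer for different erased sets.

\begin{thm}\label{thm:pcp}
The $T$-player game of any label cover instance $\Psi$ has the following properties.
\begin{enumerate}
\item \textbf{Yes case:} If $\val(\Psi)=1$, there are answers $x(s)\in X(s,\emptyset)$ such that $x(s)_i$ depends only on the question of player $i$.
\item \textbf{No case:} If $\val(\Psi)\leq\delta$, then every strategy with $m$ erasures satisfies, for all $\tau\geq2^{1-m/2}$,
\[
\Pr_s[\zeta(s)\geq\tau]\leq 2T^2\delta/\tau^2 .
\]
\end{enumerate}
\end{thm}

Composing this game with a low-dimensional Gaussian gadget gives our main theorem. None of its parameters has to be constant.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $k\geq2$, $\Lambda\geq1$ and $1/\eta\geq2$ be integers. From a $3$-SAT formula $\varphi$ of size $n$ one can construct, deterministically and in time $N^{O(k)}$, an unweighted $k$-uniform hypergraph $\mathcal H$ on $N$ vertices, where
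\begin{equation}\label{eq:size}
\frac{k\Lambda}{\eta}\;\leq\;\log N\;\leq\;\left(\frac{\Lambda\log n}{\eta^4}+\frac{k\Lambda^2}{\eta^6}\right)\log^C\frac{k\Lambda}{\eta},
\end{equation}
such that:
\begin{enumerate}
\item \textbf{Yes case:} If $\varphi$ is satisfiable, then the vertex set of $\mathcal H$ is the union of $k$ vertex covers, each of size at most $(1+\eta)N/k$.
\item \textbf{No case:} If $\varphi$ is unsatisfiable, then every independent set of $\mathcal H$ has size less than $2^{-\Lambda}N$.
\end{enumerate}
\end{thm}

\subsubsection{Implications for Hypergraph Vertex Cover}
Dinur, Guruswami, Khot and Regev~\cite{DGKR} proved that factor $k-1-\eps$ is NP-hard for constant $k\geq3$, and that factor $\lfloor k/2\rfloor-\eps$ is hard even for polylogarithmic $k$. The paper~\cite{KM} raised the first bound to $k-\eps$ for $k\geq4$ and to $1+\sqrt2-\eps$ for $k=3$. OpenAI then proved the Unique Games Conjecture~\cite{UGT}, which by Khot and Regev~\cite{KR} gives $k-\eps$ for all constant $k\geq2$ and $\eps>0$. They also gave a direct proof for graphs~\cite{OVC}. On the algorithmic side, Halperin~\cite{Halperin} achieves factor $k-\Omega_k(\log\log N/\log N)$, and for graphs Karakostas~\cite{Karakostas} achieves $2-\Omega(1/\sqrt{\log N})$.

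With constant parameters, Theorem~\ref{thm:main} recovers the NP-hardness of factor $k-\eps$ for every $k\geq2$, without unique or $2$-to-$2$ games. Letting the parameters vary gives the next theorem. Quasi-NP-hard means hard under deterministic reductions that run in time $2^{(\log n)^{O(1)}}$.

\begin{thm}\label{thm:vc}
There is an absolute constant $C$ for which the following problems on $k$-uniform hypergraphs with $N$ vertices are quasi-NP-hard.
\begin{enumerate}
\item For any fixed $k\geq2$, approximating the minimum vertex cover within factor
\[
k-\frac{(\log\log N)^C}{(\log N)^{1/6}} .
\]
\item For any fixed $k\geq2$ and $\eps>0$, distinguishing hypergraphs with an independent set of size at least $(1-\frac1k-\eps)N$ from those with no independent set of size $N\cdot2^{-\sqrt{\log N}/(\log\log N)^C}$.
\item For any fixed $\eps>0$, approximating the minimum vertex cover within factor $k-\eps$ on instances with $k\geq(\log N)^{1/7}/(\log\log N)^C$.
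\end{enumerate}
\end{thm}

The second item replaces the constant soundness of~\cite[Theorem 4.1]{KM}. The density $1-\frac1k$ in it is optimal, since beyond it the $k$-approximation finds an independent set of linear size. Khot and Saket~\cite{KS} obtained the smaller soundness $2^{-(\log N)^{1-\eps}}$ for $k=4$, but with an independent set of density about $\frac12$ in the Yes case, rather than $\frac34$.

\begin{remark}
We do not determine the optimal exponents. To match the algorithms, the exponent $1/6$ in the first item would have to become $1/2$ for graphs and $1$ for $k\geq3$. The natural target in the second item is polynomially small soundness. Also, our reduction is not of near-linear size, so it does not strengthen the near-exponential time bound that~\cite{KM} prove for factor $k-1-\eps$.
\end{remark}

\subsection{Other Implications}
\paragraph{Almost $k$-partite hypergraphs:} In the Yes case of Theorem~\ref{thm:main}, at most $\eta N$ vertices lie in more than one of the $k$ covers. Delete them. Every remaining hyperedge has exactly one vertex in each cover, so what remains is $k$-partite. Thus Theorem~\ref{thm:vc} holds for almost $k$-partite hypergraphs. For constant parameters, Bansal and Khot~\cite{BK} derived this from the Unique Games Conjecture.

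\paragraph{Coloring and odd cycles:} The case $k=2$ yields two results about graphs.
\begin{thm}\label{thm:graphs}
There is an absolute constant $C$ for which the following problems on graphs with $N$ vertices are quasi-NP-hard.
\begin{enumerate}
\item For any fixed $\eps>0$, given a graph that becomes bipartite after deleting $\eps N$ vertices, properly coloring half of its vertices with $2^{\sqrt{\log N}/(\log\log N)^C}$ colors.
\item Approximating the least number of vertices whose deletion leaves a bipartite graph within factor $(\log N)^{1/6}/(\log\log N)^C$.
\end{enumerate}
\end{thm}

\subsection{Techniques}
The closest earlier work is the direct reduction for graphs in~\cite{OVC}. Our outline follows that work as we understand it: one label cover constraint is placed on every pair of players, the intended solution thresholds a sum of random weights, and labels are extracted from the gradient of a distance function. We claim no novelty for this outline. Our contribution is a short encoding of the answers, and an analysis in which the number of players grows only polylogarithmically with $\Lambda$.

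\subsubsection{Multi-Player PCPs}
Suppose that answers computed with $S$ erased and with $S'$ erased are both close to a third answer. Typically there are then players $i\in S$ and $j\in S'$ such that the first answer labels $j$ without seeing the question of $i$, the second labels $i$ without seeing the question of $j$, and the two labels are compatible. This is a strategy for $\Psi$, and it proves Theorem~\ref{thm:pcp}.

\subsubsection{Hypergraph Vertex Cover}
We encode each partial answer $x$ by a vector $w_x\in\R^d$. A vertex is essentially a seed $s$ together with $k$ Gaussian vectors $g_0,\ldots,g_{k-1}$, and its intended color is the index $a$ that maximizes $\ip{g_a}{w_{x(s)}}$. A hyperedge consists of the $k$ cyclic shifts of a vertex, each slightly perturbed. A perturbation may change the questions of a few players. It may also move the Gaussians by any vector that is almost orthogonal to the encodings of all valid answers. Perturbations seldom change the color, so the intended coloring is almost $k$-partite.

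Given an independent set, we consider the distance to it when the players in $S$ are erased. The gradient of this function is a signed mixture of encodings of valid answers, so it defines a strategy. The average of these functions over $S$ is not concentrated, and hence its gradient is sometimes large. A mixture of pairwise far answers is short, so the strategy must have noticeable agreement.

\paragraph{Our improvement:} A long code would make $d$ exponential in the length of an answer. However, we only need sums of about $\Lambda/\eta^2$ pairwise far answers to be short. This is one half of the restricted isometry property of compressed sensing~\cite{CT}, and a union bound in the style of~\cite{BDDW} achieves it with $d$ nearly linear in the length of an answer. Each coordinate of our encoding reads polylogarithmically many players. That is enough to separate far answers, and it lets us erase a player cheaply once $T\approx\eta^{-2}$. Finally, a moment inequality of Pisier turns an independent set of density $2^{-\Lambda}$ into a labeling of value about $2^{-\Lambda}$, while the agreement stays polynomial in $\eta/\Lambda$. Answers therefore have about $T^2\Lambda$ bits, and $d\approx\Lambda^2/\eta^6$.

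\paragraph{Statement of AI Use:} This manuscript, including its proofs, was produced by an AI model.

\section{Preliminaries}
\paragraph{Notations:} Logarithms are to base $2$ unless written $\ln$. A set of vertices is independent if it contains no hyperedge, that is, if its complement is a vertex cover. Gaussian vectors are always standard.

\subsection{PCPs}
The next theorem follows from the PCP theorem~\cite{AS,ALMSS} by applying parallel repetition~\cite{Raz} to the clause--variable game. The lower bound on $|E|$ can be arranged by taking disjoint copies.

\begin{thm}\label{thm:lc}
There is a constant $c$ such that for every integer $\ell\geq1$, a $3$-SAT formula $\varphi$ of size $n\geq2$ can be mapped in time $n^{c\ell}$ to a label cover instance $\Psi$ with $n^\ell\leq|E|\leq n^{c\ell}$ and $|\Sigma|\leq2^{c\ell}$, such that:
\begin{enumerate}
\item \textbf{Yes case:} If $\varphi$ is satisfiable, then $\val(\Psi)=1$.
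\item \textbf{No case:} If $\varphi$ is unsatisfiable, then $\val(\Psi)\leq2^{-\ell}$.
\end{enumerate}
\end{thm}

\subsection{Gaussian Space}
Pisier~\cite[Theorem 2.2]{Pisier} proved that $\E\psi(F(g)-\E F)\leq\E\psi(\frac\pi2\ip{\nabla F(g)}{g'})$ for Lipschitz $F$, convex $\psi$ and independent Gaussians $g,g'$. Taking $\psi(y)=y^q$ gives the form we use.

\begin{lemma}\label{lem:pisier}
If $F\colon\R^D\to\R$ is Lipschitz, $g$ is Gaussian and $q\geq2$ is an even integer, then
\[
\E|F(g)-\E F|^q\leq\left(\frac{\pi\sqrt q}{2}\right)^q\E\|\nabla F(g)\|_2^q .
\]
\end{lemma}

\begin{lemma}\label{lem:hull}
Let $W\subseteq\R^D$ be finite and nonempty, and let $F$ be $1$-Lipschitz for the seminorm $\|h\|=\max_{w\in W}|\ip hw|$. Then for almost every $g$, the gradient $\nabla F(g)$ exists and lies in the convex hull of $W\cup-W$.
\end{lemma}
\begin{proof}
The gradient exists almost everywhere by Rademacher's theorem. Where it exists, $\ip{\nabla F(g)}h\leq\|h\|$ for every $h$, so no hyperplane separates it from the convex hull.
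\end{proof}

\begin{lemma}\label{lem:ties}
Let $Y_0,\ldots,Y_{k-1}$ be independent real Gaussians, let $\theta=\sqrt{2\ln k}$ and let $0\leq\lambda\leq\theta$. Then $\Pr[Y_0\geq\max_aY_a-\lambda]\leq e^{\lambda\theta}/k$.
\end{lemma}
\begin{proof}
Write $Y^*=\max_aY_a$. The event says that $Y_0$ becomes the largest when it is increased by $\lambda$. By a change of variables and symmetry, its probability is
\[
\E\big[e^{\lambda Y_0-\lambda^2/2}\,1_{Y_0=Y^*}\big]\leq\frac1k\E e^{\lambda Y^*}.
\]
By Jensen's inequality, $\E e^{\lambda Y^*}\leq(\E e^{\theta Y^*})^{\lambda/\theta}\leq(ke^{\theta^2/2})^{\lambda/\theta}=e^{\lambda\theta}$.
\end{proof}

\section{The Multi-Player PCP}
This section analyzes the game and constructs the encoding of its answers.

\subsection{Proof of Theorem~\ref{thm:pcp}}
In the Yes case, every player answers according to a fixed satisfying labeling.

For the No case, sample a uniform seed $s$. Given $s$, sample three independent pairs $(S,x)$, $(S',y)$, $(S'',z)$, each consisting of a uniform tuple in $[T]^m$ and an answer that the strategy gives for that tuple. For distinct players $i,j$, let $\mathcal E_{ij}$ be the event that
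\[
i\in S\setminus S',\qquad j\in S'\setminus S,\qquad\text{and $y_{ij}$ and $x_{ji}$ satisfy the constraint on $e_{ij}$.}
\]

We first show that $\Pr[\mathcal E_{ij}]\leq\delta$. Fix $S,S'$ satisfying the first two conditions, and fix all edges of the seed other than $e_{ij}$, which remains uniform in $E$. Since $i\in S$, the distribution of $x$ depends on $e_{ij}$ only through the endpoint received by $j$. Since $j\in S'$, the distribution of $y$ depends only on the endpoint received by $i$. Given $e_{ij}$, the two answers are independent. Hence $y_{ij}$ and $x_{ji}$ define a randomized labeling of $\Psi$, which satisfies $e_{ij}$ with probability at most $\delta$.

Now fix a seed with $\zeta(s)\geq\tau$. By the Cauchy--Schwarz inequality, both $x$ and $y$ are close to $z$ with probability at least $\tau^2$. The tuple $S'$ is independent of $(x,z)$, so the probability that $x$ is close to $z$ and $S'$ misses $\Agr(x,z)$ is at most $2^{-m}$. The same holds for $S$ and $\Agr(y,z)$. Thus, with probability at least $\tau^2-2^{1-m}\geq\tau^2/2$, there are players
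\[
i\in S\cap\Agr(y,z)\qquad\text{and}\qquad j\in S'\cap\Agr(x,z).
\]
As $y_i\neq\bot$ and $x_j\neq\bot$, we have $i\notin S'$ and $j\notin S$, and in particular $i\neq j$. Moreover $z_i=y_i$ and $z_j=x_j$ differ from $\bot$, so $z\in X(s,S'')$ implies that $y_{ij}$ and $x_{ji}$ satisfy the constraint on $e_{ij}$. Therefore $\mathcal E_{ij}$ occurs. Altogether,
\[
\Pr_s[\zeta(s)\geq\tau]\cdot\frac{\tau^2}{2}\leq\sum_{i\neq j}\Pr[\mathcal E_{ij}]\leq T^2\delta,
\]
which is the claimed bound.\qed

\subsection{A Short Encoding of the Answers}
Let $\mathcal X=(\Sigma^{T-1}\cup\{\bot\})^T$ be the set of all partial answers. The encoding below does not depend on the seed.

\begin{lemma}\label{lem:encoding}
Let $r\leq T$, $t\geq2$ and $d$ be positive integers with
\[
d\geq t^2T,\qquad d\geq4(t+1)\log(2|\mathcal X|),\qquad 2^r\geq4d .
\]
In time $T^{rd}2^{O(d)}$ one can compute tuples $A_1,\ldots,A_d\in[T]^r$ and vectors $w_x\in\{0,\pm1/\sqrt d\}^d$, for $x\in\mathcal X$, such that:
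\begin{enumerate}
\item The $f$-th coordinate of $w_x$ depends only on the restriction $x|_{A_f}$, and it is zero exactly when this restriction contains $\bot$. Each player occurs in at most $2rd/T$ of the tuples.
\item If $p\leq t$, the partial answers $x^1,\ldots,x^p$ are pairwise far, and $\sigma_1,\ldots,\sigma_p\in\{\pm1\}$, then
\[
\Big\|\sum_{h=1}^p\sigma_hw_{x^h}\Big\|_2^2\leq9p .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We first choose the tuples so that each player occurs in at most $2rd/T$ of them, and so that
\begin{equation}\label{eq:sampler}
\text{every $Z\subseteq[T]$ with $|Z|\leq T/2$ contains fewer than $T$ of the tuples.}
\end{equation}
For independent uniform tuples, the Chernoff bound shows that the first condition fails with probability at most $Te^{-rd/(3T)}\leq T2^{-r}\leq1/4$. The second fails with probability at most $2^T(d2^{-r})^T\leq2^{-T}\leq 1/4$. So suitable tuples exist, and exhaustive search finds them.

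Next choose independent uniformly random functions $\chi_f\colon(\Sigma^{T-1})^r\to\{\pm1\}$. Let the $f$-th coordinate of $w_x$ be $\chi_f(x|_{A_f})/\sqrt d$, or zero if the restriction contains $\bot$. The first item holds.

Fix answers and signs as in the second item. Say that an index $h$ collides at $f$ if $A_f\subseteq\Agr(x^h,x^{h'})$ for some $h'\neq h$, and let $n_f\leq p$ be the number of indices that collide at $f$. By~\eqref{eq:sampler} we have $\sum_fn_f\leq p^2T$, and so
\[
\sum_fn_f^2\leq p^3T\leq pd .
\]
Let $\xi_f$ be $\sqrt d$ times the $f$-th coordinate of the sum of $\sigma_hw_{x^h}$ over the indices that do not collide at $f$. The nonzero terms of this sum read distinct entries of $\chi_f$. Hence $\xi_f$ is a sum of at most $p$ independent signs, and $\xi_1,\ldots,\xi_d$ are independent. With an auxiliary real Gaussian $G$,
\[
\E e^{\xi_f^2/(4p)}=\E e^{\xi_fG/\sqrt{2p}}\leq\E e^{G^2/4}=\sqrt2 .
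\]
By Markov's inequality, the bad event $\sum_f\xi_f^2>4pd$ has probability at most $(\sqrt2/e)^d\leq2^{-d/2}$. If it does not occur, the triangle inequality gives $\|\sum_h\sigma_hw_{x^h}\|_2\leq2\sqrt p+\sqrt p$, as required.

There are at most $(2|\mathcal X|)^{t+1}\leq2^{d/4}$ choices of $p$, answers and signs, so the expected number of bad events is less than $1$. Fix the at most $d|\mathcal X|$ entries of the functions $\chi_f$ one at a time, never increasing the conditional expectation of this number. Each conditional probability can be computed exactly in time polynomial in $d$, by convolving the distributions of the $\xi_f^2$. At the end no bad event occurs.
\end{proof}

\section{The Hypergraph Vertex Cover Result}
We now prove Theorem~\ref{thm:main}, and then deduce Theorems~\ref{thm:vc} and~\ref{thm:graphs}.

\subsection{The Construction for Theorem~\ref{thm:main}}
\paragraph{Parameters:} Let $L=\max\{L_0,\lceil\log(k\Lambda/\eta)\rceil\}$, where $L_0$ is a sufficiently large absolute integer constant. Set
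\begin{gather*}
\gamma=\eta/L,\qquad q=2L\Lambda,\qquad \ell=L^3\Lambda,\qquad m=r=L^2,\qquad M=2^{L^4},\\
T=L^{10}/\eta^2,\qquad t=L^4\Lambda/\eta^2,\qquad d=L^4\Lambda\,tT^2=L^{28}\Lambda^2/\eta^6 .
\end{gather*}
We have $k\Lambda/\eta\leq2^L$, $\;t,T\leq2^{3L}$ and $d\leq2^{7L}$, and $d$ is a perfect square.

Take $\Psi$ from Theorem~\ref{thm:lc} with parameter $\ell$, and form its $T$-player game. Since $\log|\mathcal X|=O(T^2L^3\Lambda)$ and $T\geq\eta^{-2}$, the hypotheses of Lemma~\ref{lem:encoding} hold. Let $w_x$ be the vectors that it provides.

\paragraph{Points:} A point is a pair $P=(s,g)$, where $s$ is a seed and $g=(g_a)_{a\in\Z_k}\in(\R^d)^k$. In a random point, $s$ is uniform and $g$ is an independent Gaussian. For $b\in\Z_k$, define the shift $R^b$ by $(R^bg)_a=g_{a+b}$ and $R^b(s,g)=(s,R^bg)$. Shifts preserve the Gaussian measure. For $S\in[T]^m$, define the seminorm
\[
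\|g\|_{s,S}=\max_{a\in\Z_k}\ \max_{x\in X(s,S)}|\ip{g_a}{w_x}| .
\]
Two points $(s,g)$ and $(s',g')$ are \emph{near} if some $S\in[T]^m$ satisfies $s\sim_Ss'$ and $\|g-g'\|_{s,S}\leq\gamma$. A sequence of points $P_0,\ldots,P_{k-1}$ is \emph{linked} if $P_b$ is near $R^bP_0$ for every $b\in\Z_k$. (This is automatic for $b=0$.)

\paragraph{The hypergraph:} Divide $\R$ into $M$ closed intervals with disjoint interiors and rational finite endpoints, each of Gaussian measure $\big(1\pm\frac{\eta}{10kd}\big)/M$. Numerical integration finds such intervals in time polynomial in $M$. A box is a product of $kd$ of these intervals, and a cell is a set $\{s\}\times B$, where $s$ is a seed and $B$ is a box. The probability that a random point lies in a given cell is at least $1-\eta/10$ times the reciprocal of the number of cells. The hypergraph $\mathcal H$ is defined as follows.
\begin{enumerate}
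\item Its vertices are $2^q$ copies of each cell.
\item A set of $k$ distinct vertices is a hyperedge if one can choose a point in each of their cells so that, in some order, these $k$ points are linked.
\end{enumerate}
The number of vertices is $N=|E|^{\binom T2}M^{kd}2^q$, which satisfies~\eqref{eq:size}. For each ordered $k$-tuple of vertices and each choice of the $k-1$ erased tuples, the existence of linked points is decided by a rational linear program of size polynomial in $N$. Theorem~\ref{thm:lc} and Lemma~\ref{lem:encoding} also take time polynomial in $N$. The total running time is therefore $N^{O(k)}$.

\subsection{Completeness Analysis}
\begin{lemma}\label{lem:completeness}
If $\val(\Psi)=1$, then the vertex set of $\mathcal H$ is the union of $k$ vertex covers, each of size at most $(1+\eta)N/k$.
\end{lemma}
\begin{proof}
Let $x(s)$ be the answers from the Yes case of Theorem~\ref{thm:pcp}. Let $x(s,S)\in X(s,S)$ be obtained from $x(s)$ by putting $\bot$ on $S$. Note that $x(s,S)=x(s',S)$ whenever $s\sim_Ss'$. For a point $P=(s,g)$, put
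\[
Y_a(P)=\ip{g_a}{w_{x(s)}},\qquad Z_{a,S}(P)=\ip{g_a}{w_{x(s)}-w_{x(s,S)}} .
\]
Call $P$ \emph{stable} if $|Z_{a,S}(P)|\leq2\gamma$ for all $a$ and $S$, and \emph{$a$-leading} if $Y_a(P)\geq\max_bY_b(P)-10\gamma$. Let $C_a$ be the set of vertices whose cell contains a point that is unstable or $a$-leading. Every point is $a$-leading for some $a$, so every vertex lies in some $C_a$.

We show that $C_a$ is a vertex cover. If $P$ and $P'$ are stable and near, then evaluating both at their common answer $x(s,S)$ gives
\[
|Y_b(P)-Y_b(P')|\leq2\gamma+\gamma+2\gamma=5\gamma\qquad\text{for all }b .
\]
Let $P_0,\ldots,P_{k-1}$ be linked points witnessing a hyperedge. If one of them is unstable, its vertex lies in $C_a$. Otherwise choose $b$ so that $Y_{a+b}(P_0)$ is the largest score of $P_0$. The point $R^bP_0$ is stable and has its largest score at index $a$. Since $P_b$ is near it, $P_b$ is $a$-leading, and its vertex lies in $C_a$.

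It remains to bound $|C_a|$. Both $w_{x(s)}$ and $w_{x(s)}-w_{x(s,S)}$ have norm at most $1$. Hence, if a random point $P$ lies in a cell of $C_a$, then one of the following three events occurs.
\begin{enumerate}
\item \emph{The box of $P$ has Euclidean diameter more than $\gamma$.} By Chebyshev's inequality, the bounded intervals lie in $[-2\sqrt M,2\sqrt M]$. So at most $4M^{3/4}+2$ intervals are longer than $M^{-1/4}$, and each has measure at most $2/M$. As $\sqrt{kd}\,M^{-1/4}\leq\gamma$, this event has probability at most $12kd\,M^{-1/4}\leq2^{-L^2}$.
\item \emph{$|Z_{b,S}(P)|>\gamma$ for some $b$ and $S$.} By the first item of Lemma~\ref{lem:encoding}, given $s$, the variable $Z_{b,S}(P)$ is a centered normal variable of variance at most $2mr/T=2\gamma^2/L^4$. So this event has probability at most $2kT^me^{-L^4/4}\leq2^{-L^2}$.
\item \emph{$Y_a(P)\geq\max_bY_b(P)-12\gamma$.} Since $w_{x(s)}$ is a unit vector, the scores are independent Gaussians. We have $12\gamma\sqrt{2\ln k}\leq\eta/10$, so by Lemma~\ref{lem:ties} this event has probability at most $e^{\eta/10}/k$.
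\end{enumerate}
The three probabilities sum to at most $(1+0.3\eta)/k$. Therefore
\[
\frac{|C_a|}{N}\leq\frac{1+0.3\eta}{(1-0.1\eta)k}\leq\frac{1+\eta}{k}.\qedhere
\]
\end{proof}

\subsection{Tools for the Soundness Analysis}
The following lemma is the only place where the value of $\Psi$ enters the soundness analysis.

\begin{lemma}\label{lem:gradient}
Suppose that $\val(\Psi)\leq2^{-\ell}$. For each seed $s$ and each $S\in[T]^m$, let $F_{s,S}\colon(\R^d)^k\to\R$ be $1$-Lipschitz for $\|\cdot\|_{s,S}$, and suppose that $F_{s,S}=F_{s',S}$ whenever $s\sim_Ss'$. Then the functions $F_s=\E_SF_{s,S}$ satisfy
\[
\E_{s,g}\|\nabla F_s(g)\|_2^q\leq\big(5/\sqrt t\big)^q .
\]
\end{lemma}
\begin{proof}
Let $w_{x,a}\in(\R^d)^k$ be the vector that has $w_x$ in component $a$ and zero elsewhere. Fix $g$ at which the conclusion of Lemma~\ref{lem:hull} holds for all of the finitely many functions $F_{s,S}$. Almost every $g$ has this property. For each $S$ and each $\sim_S$-class of seeds, choose a distribution on triples $(x,a,\sigma)\in X(s,S)\times\Z_k\times\{\pm1\}$ such that
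\[
\nabla F_{s,S}(g)=\E[\sigma w_{x,a}] .
\]
The marginal distributions of $x$ form a strategy with $m$ erasures. Let $\zeta(s)$ be its agreement.

Fix $s$ and sample $t$ independent triples $(x^h,a_h,\sigma_h)$, each with its own uniform $S$. The vector
\[
\bar w=\frac1t\sum_{h=1}^t\sigma_hw_{x^h,a_h}
\]
has expectation $\nabla F_s(g)$, and its norm is always at most $1$. With probability at least $1-t^2\zeta(s)$, the answers $x^h$ are pairwise far. In that case, applying Lemma~\ref{lem:encoding} in each component gives
\[
\|\bar w\|_2^2\leq\frac1{t^2}\sum_{a\in\Z_k}9\,|\{h : a_h=a\}|=\frac9t .
\]
By convexity of the norm,
\[
\|\nabla F_s(g)\|_2\leq\min\big\{1,\;3/\sqrt t+t^2\zeta(s)\big\}.
\]
In particular, the gradient has norm at most $4/\sqrt t$ unless $\zeta(s)\geq t^{-3}$. Since $t^{-3}\geq2^{-9L}\geq2^{1-m/2}$, Theorem~\ref{thm:pcp} applies with $\tau=t^{-3}$ and gives
\[
\E_s\|\nabla F_s(g)\|_2^q\leq\big(4/\sqrt t\big)^q+2T^2t^6\,2^{-\ell}.
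\]
Now $2T^2t^6\cdot t^{q/2}\leq2^{1+24L+3L^2\Lambda}\leq2^{\ell}$. So the right-hand side is at most $(4^q+1)t^{-q/2}\leq(5/\sqrt t)^q$. Averaging over $g$ proves the lemma.
\end{proof}

\subsection{Soundness Analysis}
\begin{lemma}\label{lem:soundness}
If $\val(\Psi)\leq2^{-\ell}$, then every independent set of $\mathcal H$ has size less than $2^{-\Lambda}N$.
\end{lemma}
\begin{proof}
Suppose that $I$ is an independent set with $|I|\geq2^{-\Lambda}N$. Let $J$ be the union of the cells that have at least $k$ copies in $I$. No sequence of $k$ points of $J$ is linked, since otherwise we could choose distinct copies of their cells in $I$, and these would form a hyperedge.

The cells of $J$ make up a fraction at least $2^{-\Lambda}-k2^{-q}\geq2^{-\Lambda-1}$ of all cells. So a random point lies in $J$ with probability at least $2\beta$, where $\beta=2^{-\Lambda-3}$. Write $J_s=\{g : (s,g)\in J\}$, and call $s$ \emph{heavy} if $J_s$ has Gaussian measure at least $\beta$. At least a $\beta$ fraction of the seeds are heavy.

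Define
\[
F_{s,S}(g)=\min\Big\{\gamma,\ \inf\big\{\|g-g'\|_{s,S} : (s',g')\in J,\ s'\sim_Ss\big\}\Big\},
\]
where the infimum of the empty set is $+\infty$, and let $F_s=\E_SF_{s,S}$. Each $F_{s,S}$ is $1$-Lipschitz for $\|\cdot\|_{s,S}$ and depends only on the $\sim_S$-class of $s$. Thus Lemma~\ref{lem:gradient} applies.

Let $g\in J_s$. Clearly $F_s(g)=0$. On the other hand, there is $b\in\Z_k$ such that no point of $J$ is near $R^b(s,g)$, because otherwise $(s,g)$ would be the first point of a linked sequence in $J$. For this $b$ we have $F_{s,S}(R^bg)=\gamma$ for every $S$, and so $F_s(R^bg)=\gamma$. Hence $J_s$ is covered by the $k$ shifts of the set $\{F_s=\gamma\}$.

It follows that for a heavy seed, $F_s$ takes each of the values $0$ and $\gamma$ with probability at least $\beta/k$. One of these values is at distance at least $\gamma/2$ from the mean of $F_s$. Since $q\geq2\Lambda+6+\log k$, we obtain
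\[
\E_{s,g}|F_s(g)-\E F_s|^q\geq\frac{\beta^2}{k}\left(\frac\gamma2\right)^q\geq\left(\frac\gamma4\right)^q .
\]
By Lemmas~\ref{lem:pisier} and~\ref{lem:gradient}, the left-hand side is at most $\big(\frac{5\pi}2\sqrt{q/t}\big)^q$. Therefore
\[
\gamma\leq10\pi\sqrt{q/t}=10\pi\gamma\sqrt{2/L},
\]
which is false when $L_0$ is large enough.
\end{proof}

Theorem~\ref{thm:lc} and Lemmas~\ref{lem:completeness} and~\ref{lem:soundness} together prove Theorem~\ref{thm:main}.

\subsection{Proofs of Theorems~\ref{thm:vc} and~\ref{thm:graphs}}
By the lower bound in~\eqref{eq:size}, $\log(k\Lambda/\eta)\leq\log\log N$. We write $\widetilde O(\cdot)$ to hide a fixed power of $\log\log N$. In each of the choices below $k$, $\Lambda$ and $1/\eta$ are at most polylogarithmic in $n$, so the reduction runs in quasi-polynomial time.

Suppose that $\Lambda=\lceil\log(1/\eta)\rceil$. In the Yes case, an approximation within factor $k-2k\eta$ returns a cover of size at most $(1-2\eta)(1+\eta)N\leq(1-\eta)N$. In the No case every cover is larger than this. So such an approximation decides whether $\varphi$ is satisfiable.

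\begin{proof}[Proof of Theorem~\ref{thm:vc}]
For the first item, take $1/\eta=\lceil\sqrt{\log n}\rceil$ and $\Lambda=\lceil\log(1/\eta)\rceil$. Then~\eqref{eq:size} gives $\log N=\widetilde O(\eta^{-6})$, that is, $2k\eta=\widetilde O((\log N)^{-1/6})$.

For the second item, take a constant $\eta\leq\eps$ and $\Lambda=\lceil\log n\rceil$. Then $\log N=\widetilde O(\Lambda^2)$, which gives the stated bound on $2^{-\Lambda}$.

For the third item, assume $\eps\leq1$ and take $k=\lceil(\log n)^{1/3}\rceil$, $1/\eta=\lceil2k/\eps\rceil$ and $\Lambda=\lceil\log(1/\eta)\rceil$. Then $2k\eta\leq\eps$ and $\log N=\widetilde O(k^7)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Take $k=2$. In the Yes case, deleting the at most $\eta N$ vertices common to the two covers leaves a bipartite graph. In the No case, a set of vertices that is properly colored with $K$ colors has size less than $K2^{-\Lambda}N$. With the parameters used for the second item of Theorem~\ref{thm:vc}, coloring half of the vertices therefore needs more than $2^{\Lambda-1}$ colors in the No case. This proves the first item. With the parameters used for the first item of Theorem~\ref{thm:vc}, more than $N/2$ deletions are needed in the No case. The resulting gap of $1/(2\eta)$ proves the second item.
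\end{proof}

\end{document}
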